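\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rd}[2]{[#1]_{#2}}
\let\le\leqslant
\let\ge\geqslant

\begin{document}

\title{Universal graphs for planarity by rounding ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Esperet, Joret, and Morin that some graph with $(1+o(1))n$ vertices and $n^{1+o(1)}$ edges has all $n$-vertex planar graphs as subgraphs. Like theirs, our proof covers every subgraph of the strong product of a graph of bounded treewidth and a path. It replaces the sequences of balanced search trees behind earlier constructions by one formula, a sum of three rounded ranks, and it uses only $O(n\log^7 n)$ edges. We then deduce that the $n$-vertex planar graphs have an induced-universal graph with $n(\log n)^{O(1)}$ vertices and edges.
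\end{abstract}

\maketitle

\section{Introduction}

A graph is \emph{universal} for a family of graphs if it has a subgraph isomorphic to each member of the family. How sparse can such a graph be when the family consists of the planar graphs on $n$ vertices?

Forests of stars already force $\Omega(n\log n)$ edges (see~\cite{EJM}). This many edges suffice for trees~\cite{CG}, and $O(n)$ suffice for planar graphs of bounded degree~\cite{Cap}. For all planar graphs, the bound $O(n^{3/2})$ of Babai, Chung, Erd\H{o}s, Graham, and Spencer~\cite{BCEGS} stood until Esperet, Joret, and Morin~\cite{EJM} lowered it to $n^{1+o(1)}$, using only $(1+o(1))n$ vertices. The purpose of this paper is to give an elementary proof of their result. The proof also gives a better bound.

\begin{theorem}\label{thm:planar}
Some graph with $(1+o(1))n$ vertices and $O(n\log^7 n)$ edges is universal for the $n$-vertex planar graphs.
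\end{theorem}

As in~\cite{EJM}, we work with graph products. The \emph{strong product} $A\boxtimes B$ has vertex set $V(A)\times V(B)$, and two distinct pairs are adjacent when their entries are equal or adjacent in each coordinate. Let $\Q_t$ be the class of all subgraphs of products $H\boxtimes P$, where $H$ has treewidth at most $t$ and $P$ is a path. Our main result is the following. Here and below, logarithms are binary and the constants in $O(\cdot)$ are absolute.

\begin{theorem}\label{thm:main}
For all integers $n\ge2$ and $t\ge1$ and every $0<\epsilon\le1$, the $n$-vertex graphs in $\Q_t$ have a universal graph with at most $\lceil(1+\epsilon)n\rceil$ vertices and $O(\epsilon^{-2}t^2n\log^6 n)$ edges.
\end{theorem}

Taking $\epsilon=1/\sqrt{\log n}$ gives $(1+o(1))n$ vertices and $O(t^2n\log^7n)$ edges. This implies the main theorem of Esperet, Joret, and Morin~\cite[Theorem~2]{EJM}, which has $(1+o(1))n$ vertices and $t^2n\cdot2^{O(\sqrt{\log n\log\log n})}$ edges. Theorem~\ref{thm:planar} follows through the product structure theorem of Dujmovi\'c, Joret, Micek, Morin, Ueckerdt, and Wood.

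\begin{theorem}[\cite{DJMMUW}]\label{thm:product}
Every planar graph belongs to $\Q_8$.
\end{theorem}

Graphs of bounded genus, apex-minor-free graphs, and $k$-planar graphs also lie in $\Q_t$ for a suitable constant $t$~\cite{DJMMUW,DMW}, so Theorem~\ref{thm:planar} extends to them.

\medskip\noindent\textbf{Earlier proofs.}
The proof in~\cite{EJM} stores each row of $H\boxtimes P$ in a search tree. The difficulty is to keep every tree almost perfectly balanced while changing it very little from row to row. For this, \cite{EJM} imports the bulk tree sequences of Dujmovi\'c, Esperet, Gavoille, Joret, Micek, and Morin~\cite{DEGJMM}. Gawrychowski and Janczewski~\cite{GJ} found a simpler substitute, B-trees rebuilt one level per row, which reduces the overhead in~\cite{EJM} to $2^{O(\sqrt{\log n})}$. Recently Rotbart~\cite{Rot} tightened these B-trees and obtained adjacency labels of $\log n+O(\log\log n)$ bits for planar graphs. He does not count edges, though his trees could plausibly be used in~\cite{EJM} to get a polylogarithmic overhead as well. All of these arguments pad the rows so that consecutive rows are similar, maintain a balance invariant under restructuring, encode the transitions between trees, and use a further weighted code for the row numbers.

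Our proof has none of these steps. We cut the rows into blocks of about $\log n$ rows and rank all vertices in one lexicographic order. A point of a row is then placed at the sum of its ranks in the previous, current, and next block. With each new row, the first summand loses one binary digit and the third gains one. This is formula~\eqref{eq:f} below, and the three properties we need can be read off from it.

Several ingredients are borrowed. Representing $H$ by intervals, and sending an interval to its highest node in a binary tree, come from~\cite{DEGJMM,EJM}; for us that tree is the fixed one given by divisibility by powers of $2$. Changing one digit per row is in the spirit of the level-by-level rebuilding in~\cite{GJ}, and of bit-fixing routing in butterfly networks. The final reduction of the number of vertices is due to Alon, Capalbo, Kohayakawa, R\"odl, Ruci\'nski, and Szemer\'edi~\cite{ACKRRS}, and is also used in~\cite{EJM}. We prove everything needed for Theorem~\ref{thm:main} except Hall's marriage theorem.

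\medskip\noindent\textbf{Induced-universal graphs.}
A graph is \emph{induced-universal} for a family if it has an induced copy of each member. A second result of~\cite{EJM} is such a graph for the $n$-vertex members of $\Q_t$, with $n\cdot2^{O(\sqrt{\log n\log\log n})}(\log n)^{O(t^2)}$ vertices and edges. Dujmovi\'c, Gavoille, Joret, Micek, Morin, and Wood~\cite{DGJMMW} obtained the bound $n\cdot2^{O(t\sqrt{\log n})}$, and also $n^{1+o(1)}$ for every proper minor-closed class. Rotbart's labels give $n(\log n)^{O(t)}$ vertices when $t\le\log n$. With a short additional argument, our construction gives this bound for the edges too.

\begin{theorem}\label{thm:induced}
For all integers $n\ge2$ and $t\ge1$, the $n$-vertex graphs in $\Q_t$ have an induced-universal graph with at most $n(t+\log n)^{O(t)}$ vertices and edges.
\end{theorem}

\noindent\textbf{Paper organization.}
Section~\ref{sec:prel} collects two standard facts, and Section~\ref{sec:universal} proves Theorem~\ref{thm:main}. Section~\ref{sec:induced}, which is not needed for that proof, deduces Theorem~\ref{thm:induced}.

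\section{Preliminaries}\label{sec:prel}

\subsection{Treewidth and intervals}

A \emph{tree-decomposition} of $H$ assigns a \emph{bag} of vertices of $H$ to each node of a tree, so that the ends of each edge share a bag and the nodes whose bags contain a given vertex form a non-empty subtree. Its \emph{width} is one less than the size of a largest bag, and the least possible width is the \emph{treewidth} of $H$.

An \emph{$\omega$-representation} of $H$ gives each vertex $v$ a real interval $I_v=[a_v,b_v]$ with $a_v<b_v$ and a colour $c(v)\in\{1,\dots,\omega\}$, so that adjacent vertices have intersecting intervals and distinct vertices of the same colour have disjoint intervals. The next lemma is the familiar logarithmic bound on pathwidth in terms of treewidth.

\begin{lemma}\label{lem:intervals}
Every graph $H$ with treewidth at most $t$ and fewer than $2^L$ vertices has a $(t+1)L$-representation.
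\end{lemma}

\begin{proof}
We use induction on $L$, and may assume that $m:=|V(H)|\ge1$. Root a tree-decomposition of width at most $t$. Take a deepest node such that the bags in its subtree cover more than $m/2$ vertices, and let $S$ be its bag. A component of $H-S$ is either covered by the bags in the subtree of one child of this node, or avoids all bags in the subtree of the node. In both cases it has at most $m/2<2^{L-1}$ vertices.

Represent each component with the first $(t+1)(L-1)$ colours, and translate the representations so that intervals from different components are disjoint. Give the vertices of $S$ distinct new colours and one common interval containing all the others.
\end{proof}

\subsection{Binary expansions}

For integers $z,i\ge0$, let $\rd{z}{i}:=2^i\lfloor z/2^i\rfloor$ be the result of setting the last $i$ binary digits of $z$ to zero. This is a non-decreasing function of $z$, and
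\begin{equation}\label{eq:round}
\rd{z}{0}=z,\qquad \rd{z}{i}=0\ \text{ if }z<2^i,\qquad \rd{z}{i}-\rd{z}{i+1}\in\{0,2^i\}.
\end{equation}
For an integer $x\ge1$, let $\lambda(x)$ be the largest power of $2$ dividing $x$.

\begin{observation}\label{obs:top}
Let $0\le\alpha<\beta$ be integers, and let $x$ maximize $\lambda$ among the integers in $(\alpha,\beta]$. Then every point of $[\alpha,\beta]$ is within distance $\lambda(x)$ of $x$.
\end{observation}

\begin{proof}
Both $x-\lambda(x)$ and $x+\lambda(x)$ are multiples of $2\lambda(x)$, so neither lies in $(\alpha,\beta]$.
\end{proof}

\section{Universal graphs}\label{sec:universal}

Our construction gives the following statement, in which the number of vertices is not yet optimized.

\begin{theorem}\label{thm:technical}
Let $n$ and $\omega$ be positive integers and let $L:=\lfloor\log n\rfloor+1$. There is a graph $G_{n,\omega}$ with $3\omega nL$ vertices and $O(\omega^2nL^2)$ edges with the following property. If $H$ has an $\omega$-representation and $P$ is a path, then $G_{n,\omega}$ contains a copy of every subgraph of $H\boxtimes P$ with at most $n$ vertices.
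\end{theorem}

We first derive Theorem~\ref{thm:main} from it. Surplus vertices are removed by the method of~\cite{ACKRRS}, for which a crude union bound is enough here.

\begin{lemma}\label{lem:compress}
Let $F$ be a graph with $N\ge n\ge2$ vertices, and let $0<\epsilon\le1$. Then some graph with $m:=\lceil(1+\epsilon)n\rceil$ vertices and $O(\epsilon^{-2}\log^2N)\cdot|E(F)|$ edges is universal for the $n$-vertex subgraphs of $F$.
\end{lemma}

\begin{proof}
Let $d:=\lceil\epsilon^{-1}\log(2Nm)\rceil=O(\epsilon^{-1}\log N)$, so that $(1+\epsilon)^d\ge2^{\epsilon d}\ge2Nm$. Give each vertex of $F$ a list of $d$ elements of $\{1,\dots,m\}$, all chosen uniformly and independently. The probability that, for some $1\le s\le n$, the lists of some $s$ vertices all lie in one set of size $s$ is at most
\[
\sum_{s=1}^nN^sm^s\Bigl(\frac sm\Bigr)^{ds}\le\sum_{s=1}^n\Bigl(\frac{Nm}{(1+\epsilon)^d}\Bigr)^s\le\sum_{s=1}^n2^{-s}<1.
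\]
Fix lists for which this does not happen. By Hall's theorem, any $n$ vertices of $F$ have distinct representatives in their lists. Join two distinct elements of $\{1,\dots,m\}$ whenever they appear in the respective lists of two adjacent vertices of $F$. This creates at most $d^2|E(F)|$ edges, and distinct representatives embed any $n$-vertex subgraph of $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:technical}]
If $t\ge n$, take $K_n$. Otherwise let $\omega:=(t+1)L$. Consider an $n$-vertex graph $G\subseteq H\boxtimes P$, where $H$ has treewidth at most $t$. After deleting the vertices of $H$ that are not the first coordinate of a vertex of $G$, we have $|V(H)|\le n<2^L$. By Lemma~\ref{lem:intervals}, $H$ has an $\omega$-representation. Hence $G_{n,\omega}$ is universal for the $n$-vertex graphs in $\Q_t$. It has $O(t^2n\log^4n)$ edges and $N=3(t+1)nL^2$ vertices. Since $\log N=O(\log n)$, Lemma~\ref{lem:compress} completes the proof.
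\end{proof}

\subsection{Definition of the universal graphs}

For $0\le i<L$, let
\[
D_i:=\{0,\ -2^i,\ 2^{L-i-1},\ 2^{L-i-1}-2^i\}.
\]
The vertex set of $G_{n,\omega}$ is $\{0,\dots,L-1\}\times\{1,\dots,\omega\}\times\{1,\dots,3n\}$. Two distinct vertices are adjacent if they can be named $(i,c,x)$ and $(i',c',x')$ so that $i'\equiv i$ or $i'\equiv i+1\pmod L$, and
\begin{equation}\label{eq:adj}
|x'-x-\delta|\le\lambda(x)+\lambda(x')\qquad\text{for some }\delta\in D_i.
\end{equation}
We call $\lambda(x)$ the \emph{scale} of the vertex $(i,c,x)$.

\begin{lemma}\label{lem:count}
Each vertex of $G_{n,\omega}$ has at most $80\omega(L+2)$ neighbours whose scale is at least its own. In particular, $G_{n,\omega}$ has $O(\omega^2nL^2)$ edges.
\end{lemma}

\begin{proof}
Fix a vertex. To specify such a neighbour, first choose which of the two is named first in the definition ($2$ ways). Then choose the neighbour's first coordinate ($2$ ways), its second coordinate ($\omega$ ways), the shift $\delta$ ($4$ ways), and its scale $2^j$ ($L+2$ ways, as $3n<2^{L+2}$). By~\eqref{eq:adj}, its third coordinate is now a multiple of $2^j$ within distance $2\cdot2^j$ of a known integer, which leaves at most $5$ possibilities. Every edge is counted from at least one of its ends, and there are $3\omega nL$ vertices.
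\end{proof}

\subsection{Proof of universality}\label{sec:embedding}

Fix an $\omega$-representation of $H$ and a graph $G\subseteq H\boxtimes P$ with at most $n$ vertices. We name the vertices of $P$ by consecutive integers, and say that $(v,y)$ lies in \emph{row} $y$. Pairs of numbers are ordered lexicographically.

\begin{lemma}\label{lem:f}
There are functions $f_y\colon\R\to\{0,\dots,3n\}$, for $y\in\Z$, such that:
\begin{enumerate}
\item[(a)] if $y\equiv y'\pmod L$ and $(y,p)\le(y',p')$, then $f_y(p)\le f_{y'}(p')$;
\item[(b)] if $(v,y)\in V(G)$, then $f_y(a_v)<f_y(b_v)$;
\item[(c)] $f_{y+1}(p)-f_y(p)\in D_{y\bmod L}$ for all $y$ and $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $q\in\Z$ and $p\in\R$, define the \emph{rank}
\[
r(q,p):=\bigl|\{(v,y)\in V(G):(\lfloor y/L\rfloor,a_v)<(q,p)\}\bigr|.
\]
It is non-decreasing in the pair $(q,p)$, and $0\le r(q,p)\le n<2^L$. For $0\le i\le L$, set
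\begin{equation}\label{eq:f}
f_{qL+i}(p):=\rd{r(q-1,p)}{i}+r(q,p)+\rd{r(q+1,p)}{L-i}.
\end{equation}
This defines $f_{(q+1)L}(p)$ twice, once from $(q,L)$ and once from $(q+1,0)$. By~\eqref{eq:round}, both definitions give $r(q,p)+r(q+1,p)$.

For fixed $i$, each of the three terms in~\eqref{eq:f} is non-decreasing in $(q,p)$, which proves~(a). If $(v,y)\in V(G)$ and $q=\lfloor y/L\rfloor$, then $(v,y)$ is counted by $r(q,b_v)$ but not by $r(q,a_v)$. So the middle term strictly increases from $p=a_v$ to $p=b_v$, which proves~(b). Finally, when $i<L$ is replaced by $i+1$, the first term decreases by $0$ or $2^i$, the second is unchanged, and the third increases by $0$ or $2^{L-i-1}$. This proves~(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
By Lemma~\ref{lem:count}, it only remains to embed $G$ in $G_{n,\omega}$. For $(v,y)\in V(G)$, let $x(v,y)$ maximize $\lambda$ among the integers in $(f_y(a_v),f_y(b_v)]$. There is such an integer by~(b). Define
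\[
\zeta(v,y):=\bigl(y\bmod L,\ c(v),\ x(v,y)\bigr)\in V(G_{n,\omega}).
\]

To see that $\zeta$ is injective, let $(v,y)$ and $(w,y')$ be distinct vertices with $y\equiv y'\pmod L$ and $c(v)=c(w)$. Either $y\ne y'$, or $I_v$ and $I_w$ are disjoint. So, up to symmetry, $(y,b_v)<(y',a_w)$. Then~(a) gives
\[
x(v,y)\le f_y(b_v)\le f_{y'}(a_w)<x(w,y').
\]

Now let $(v,y)(w,y')$ be an edge of $G$, with $y'\in\{y,y+1\}$, and write $x:=x(v,y)$ and $x':=x(w,y')$. Since $v$ and $w$ are equal or adjacent in $H$, there is a point $p\in I_v\cap I_w$. Both $f_y$ and $f_{y'}$ are non-decreasing by~(a), so Observation~\ref{obs:top} yields
\[
|x-f_y(p)|\le\lambda(x)\qquad\text{and}\qquad|x'-f_{y'}(p)|\le\lambda(x').
\]
Hence~\eqref{eq:adj} holds for $\delta:=f_{y'}(p)-f_y(p)$. This shift lies in $D_{y\bmod L}$, by~(c) if $y'=y+1$ and because it is $0$ if $y'=y$. Thus $\zeta(v,y)$ and $\zeta(w,y')$ are adjacent.
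\end{proof}

\section{Induced-universal graphs}\label{sec:induced}

To obtain induced copies, we let each vertex list some of its neighbours, a classical device~\cite{KNR,Chung}. By Lemma~\ref{lem:count}, a neighbour of equal or larger scale is cheap to list. We therefore arrange that every edge can be listed in this direction while all lists stay short. Orientations and shallow tree-decompositions serve a similar purpose in~\cite{DGJMMW}. We use the following theorem of Bodlaender.

\begin{lemma}[\cite{Bod}]\label{lem:shallow}
Every graph with treewidth at most $t$ and at most $n$ vertices, where $n\ge2$, has a rooted tree-decomposition of width at most $3t+2$ and height $O(\log n)$.
\end{lemma}

\begin{lemma}\label{lem:nested}
There is $\omega=O(t\log n)$ such that every graph $H$ as in Lemma~\ref{lem:shallow} has an $\omega$-representation in which each vertex $v$ has at most $3t+2$ neighbours $w$ with $c(w)>c(v)$, and all of these satisfy $I_v\subseteq I_w$.
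\end{lemma}

\begin{proof}
Take the decomposition from Lemma~\ref{lem:shallow}. Give each node an interval of positive length, so that the children of a node have disjoint intervals inside that of their parent. The \emph{home} of $v$ is the highest node whose bag contains $v$; let $I_v$ be its interval. Reserve $3t+3$ colours for each depth, with smaller colours for greater depths, and give the vertices with a common home distinct colours reserved for its depth. Distinct vertices of the same colour then have disjoint intervals.

Let $vw\in E(H)$. The homes of $v$ and $w$ both lie on the path from the root to a bag containing $v$ and $w$, so $I_v$ and $I_w$ are nested and $c(v)\ne c(w)$. If $c(v)<c(w)$, then the home of $v$ is at least as deep as that of $w$. Hence $I_v\subseteq I_w$, and $w$ belongs to the bag of the home of $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:induced}]
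Take $\omega$ from Lemma~\ref{lem:nested}, and let $B:=2\omega+1$ and $W:=G_{2n,\omega}\boxtimes K_{2B}$. A vertex of $W$ inherits the scale of its first coordinate. Let $N^+(u)$ be the set of neighbours of $u\in V(W)$ whose scale is at least that of $u$. By Lemma~\ref{lem:count}, these sets have size at most some $\Delta=(t+\log n)^{O(1)}$, and $W$ has at most $n(t+\log n)^{O(1)}$ vertices and edges.

Let $U$ be the graph whose vertices are the pairs $(u,A)$ with $u\in V(W)$, $A\subseteq N^+(u)$, and $|A|\le9t+8$. Two pairs $(u,A)$ and $(u',A')$ are adjacent if $u'\in A$ or $u\in A'$. With $M:=(\Delta+1)^{9t+8}$, we have $|V(U)|\le M|V(W)|$ and $|E(U)|\le M^2|E(W)|$, so $U$ has the required size.

Let $G\subseteq H\boxtimes P$ have $n$ vertices, where $H$ has treewidth at most $t$. As before, we may assume that $|V(H)|\le n$. Represent $H$ as in Lemma~\ref{lem:nested}. We merge the rows in groups of $B$: let $G'$ be induced, in the strong product of $H$ and the path on $\Z$, by the pairs $(v,\lfloor z/B\rfloor)$ with $(v,y)\in V(G)$, $z\in\Z$, and $|z-y|\le\omega$. Then $G'$ has at most $2n$ vertices. Let $\zeta$ be its embedding in $G_{2n,\omega}$ from Section~\ref{sec:embedding}. Since the functions $f_j$ are non-decreasing, any two vertices $(v,j)$ and $(w,j)$ of $G'$ satisfy
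\begin{equation}\label{eq:mono}
I_v\subseteq I_w\quad\Longrightarrow\quad\text{the scale of $\zeta(v,j)$ is at most that of $\zeta(w,j)$.}
\end{equation}

For $(v,y)\in V(G)$, choose an integer $z$ with $|z-y|\le c(v)$ that maximizes the scale of $\zeta(v,\lfloor z/B\rfloor)$, and put
\[
\psi(v,y):=\bigl(\zeta(v,\lfloor z/B\rfloor),\ y\bmod 2B\bigr)\in V(W).
\]
The first coordinate determines $v$ and $\lfloor z/B\rfloor$, and so confines $y$ to $B+2\omega<2B$ consecutive integers. Hence $\psi$ is injective.

Consider an edge $(v,y)(w,y')$ of $G$, and let $z$ and $z'$ be the integers chosen for its ends. As $|z-z'|\le2\omega+1=B$, the vertices $(v,\lfloor z/B\rfloor)$ and $(w,\lfloor z'/B\rfloor)$ of $G'$ are equal or adjacent. Thus $\psi(v,y)$ and $\psi(w,y')$ are adjacent in $W$. If $v=w$, direct the edge of $G$ towards an end whose image has maximum scale. Otherwise we may assume that $c(v)<c(w)$, and we direct it towards $(w,y')$. In this case $|z-y'|\le c(v)+1\le c(w)$, so $z$ was a candidate when $z'$ was chosen. Together with~\eqref{eq:mono}, this shows that $\psi(w,y')\in N^+(\psi(v,y))$.

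Let $A(v,y)$ be the image under $\psi$ of the set of out-neighbours of $(v,y)$. We have shown that $A(v,y)\subseteq N^+(\psi(v,y))$, and $|A(v,y)|\le3(3t+2)+2=9t+8$ by Lemma~\ref{lem:nested}. So $(\psi(v,y),A(v,y))$ is a vertex of $U$. Since $\psi$ is injective, these $n$ vertices are distinct, and two of them are adjacent in $U$ exactly when the corresponding vertices are adjacent in $G$.
\end{proof}

\section{Conclusion}

Before its vertices are reduced, our universal graph for planar graphs is explicit and has $O(n\log^4n)$ edges, against the lower bound $\Omega(n\log n)$. It would be interesting to determine the right power of $\log n$. We also do not know whether $n(\log n)^{O(1)}$ edges suffice with exactly $n$ vertices, or for every proper minor-closed class.

\begin{thebibliography}{99}

\bibitem{ACKRRS}
N.~Alon, M.~Capalbo, Y.~Kohayakawa, V.~R\"odl, A.~Ruci\'nski, and E.~Szemer\'edi.
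Near-optimum universal graphs for graphs with bounded degrees.
In \emph{APPROX--RANDOM 2001}, LNCS 2129, pages 170--180, 2001.

\bibitem{BCEGS}
L.~Babai, F.~R.~K. Chung, P.~Erd\H{o}s, R.~L. Graham, and J.~H. Spencer.
On graphs which contain all sparse graphs.
In \emph{Theory and Practice of Combinatorics}, pages 21--26, 1982.

\bibitem{Bod}
H.~L. Bodlaender.
NC-algorithms for graphs with small treewidth.
In \emph{WG 1988}, LNCS 344, pages 1--10, 1989.

\bibitem{Cap}
M.~Capalbo.
Small universal graphs for bounded-degree planar graphs.
\emph{Combinatorica}, 22(3):345--359, 2002.

\bibitem{Chung}
F.~R.~K. Chung.
Universal graphs and induced-universal graphs.
\emph{J. Graph Theory}, 14(4):443--454, 1990.

\bibitem{CG}
F.~R.~K. Chung and R.~L. Graham.
On universal graphs for spanning trees.
\emph{J. London Math. Soc.}, 27(2):203--211, 1983.

\bibitem{DEGJMM}
V.~Dujmovi\'c, L.~Esperet, C.~Gavoille, G.~Joret, P.~Micek, and P.~Morin.
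Adjacency labelling for planar graphs (and beyond).
\emph{J. ACM}, 68(6):Article 42, 2021.

\bibitem{DGJMMW}
V.~Dujmovi\'c, C.~Gavoille, G.~Joret, P.~Micek, P.~Morin, and D.~R. Wood.
You can have it all: Small sparse induced-universal graphs for minor-closed classes.
arXiv:2611.14194, 2026.

\bibitem{DJMMUW}
V.~Dujmovi\'c, G.~Joret, P.~Micek, P.~Morin, T.~Ueckerdt, and D.~R. Wood.
Planar graphs have bounded queue-number.
\emph{J. ACM}, 67(4):Article 22, 2020.

\bibitem{DMW}
V.~Dujmovi\'c, P.~Morin, and D.~R. Wood.
Graph product structure for non-minor-closed classes.
\emph{J. Combin. Theory Ser. B}, 162:34--67, 2023.

\bibitem{EJM}
L.~Esperet, G.~Joret, and P.~Morin.
Sparse universal graphs for planarity.
\emph{J. London Math. Soc.}, 2023. arXiv:2010.05779.

\bibitem{GJ}
P.~Gawrychowski and W.~Janczewski.
Simpler adjacency labeling for planar graphs with B-trees.
In \emph{SOSA 2022}, pages 24--36, 2022.

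\bibitem{KNR}
S.~Kannan, M.~Naor, and S.~Rudich.
Implicit representation of graphs.
\emph{SIAM J. Discrete Math.}, 5(4):596--603, 1992.

\bibitem{Rot}
N.~Rotbart.
Tight B-trees for adjacency labeling.
arXiv:2611.11444, 2026.

\end{thebibliography}

\end{document}
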